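\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem*{splitting}{The Splitting Step}
\newtheorem*{frameproc}{The Frame Process}
\newtheorem*{searchalg}{The Search Algorithm}

\def\D{\mathcal{D}}
\def\A{\mathcal{A}}
\def\Ex{\mathbb{E}}
\def\ZZ{\mathbb{Z}}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Sharp thresholds for bootstrap percolation]{Sharp thresholds for graph and hypergraph bootstrap percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
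In $H$-bootstrap percolation, an edge of the complete $k$-uniform hypergraph on $n$ vertices becomes infected once it is the last uninfected edge of a copy of $H$. The central problem, posed for graphs by Balogh, Bollob\'as and Morris, is to find the density $p_c(n,H)$ at which a random initial set infects everything. We determine $p_c(n,H)$ up to a factor $1+O(n^{-c})$, with an explicit constant, for every strictly balanced $H$ that satisfies a stability condition, and we show that this condition cannot be omitted. This gives the sharp threshold for almost every graph and almost every $k$-uniform hypergraph, and completes its determination for cliques of all sizes and uniformities.
\end{abstract}

\maketitle

\section{Introduction}

Bootstrap percolation is a monotone cellular automaton, first considered by Chalupa, Leath and Reich~\cite{CLR}, in which an infection spreads by a local rule from a random initial set. This paper concerns a version, going back to Bollob\'as~\cite{Bol}, whose sites are the edges of a complete graph or hypergraph and whose rule is given by a fixed hypergraph $H$. We shall find the sharp threshold of this process for almost every $H$, and for every clique for which it was not already known.

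Fix $k\ge2$. A \emph{$k$-graph} is a $k$-uniform hypergraph. We identify it with its edge set, and its vertices are those that lie in an edge. Write $K_n^{(k)}$ for the complete $k$-graph on $[n]$. Given a $k$-graph $H$ and a set $G=G_0\subset K_n^{(k)}$ of infected edges, let
$$G_{t+1}\,:=\,G_t\cup\big\{f : H'\setminus G_t=\{f\}\text{ for some copy $H'$ of $H$ in }K_n^{(k)}\big\}.$$
The \emph{closure} of $G$ is $\cl{G}=\bigcup_t G_t$. We say that $G$ is \emph{closed} if $\cl G=G$, and that it \emph{percolates} if $\cl G=K_n^{(k)}$. Let $G^k_{n,p}$ contain each $k$-subset of $[n]$ independently with probability $p$, and set
$$p_c(n,H)\,:=\,\inf\big\{p : G^k_{n,p}\text{ percolates with probability at least }1/2\big\}.$$
Throughout the paper we write
$$s=v(H)-k,\qquad m=e(H)-1,\qquad \lambda=\frac{m-1}{s}=\frac{e(H)-2}{v(H)-k}.$$

The study of $p_c(n,H)$ was begun by Balogh, Bollob\'as and Morris~\cite{BBM}. They showed that $p_c(n,K_r)$ is within a poly-logarithmic factor of $n^{-1/\lambda}$, found the order of $p_c(n,K_4)$, and set the goal of understanding every graph $H$. In particular they asked which graphs have a sharp threshold, and what happens when $H$ is complete bipartite or random.

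Much is now known about the exponent of $p_c$ for graphs. It is $-1/\lambda$ for all balanced graphs, by~\cite{BBM} and Bartha and Kolesnik~\cite{BK}; the latter also proved that $p_c=O(n^{-1/\lambda})$ in the strictly balanced case. Balanced complete bipartite graphs were studied by Bayraktar and Chakraborty~\cite{BC}, and random $H$ by Bartha, Kolesnik and Kronenberg~\cite{BKK}. Recently Kolesnik, Makai, Nenadov, P\'erez-Gim\'enez, Pra{\l}at and Zhukovskii~\cite{KMN} identified the exponent of an arbitrary graph in terms of a limiting density.

Sharp thresholds have proved harder to find. The $K_3$-process detects connectivity, so $p_c(n,K_3)\sim(\log n)/n$. Angel and Kolesnik~\cite{AK} and Kolesnik~\cite{Kol} proved that $p_c(n,K_4)\sim(3n\log n)^{-1/2}$. Lubetzky and Peled~\cite{LP} used algebraic shifting to solve the case $H=K_{k+1}^{(k)}$, $k\ge3$, and Bartha, Kolesnik, Kronenberg and Peled~\cite{BKKP} solved the case $H=K_r$, $r\ge5$. In both of the last two results the constant comes from the Fuss--Catalan numbers. We shall show that they are instances of one law, which holds in the following generality.

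\begin{defn}
A $k$-graph $H$ with $v(H)>k$ is \emph{strictly balanced} if $\lambda>1$ and
\begin{equation}\label{eq:bal}
e(H[U])\,<\,1+\lambda\big(|U|-k\big)\qquad\text{whenever }U\subset V(H)\text{ and }k<|U|<v(H).
\end{equation}
A \emph{block} is a copy of $\cl H$. We call $H$ \emph{stable} if $B\cup K$ is closed whenever $B$ is a block, $K$ is a complete $k$-graph, and $V(B)\cap V(K)$ is an edge of $B$.
\end{defn}

Stability is a weak requirement. By Lemma~\ref{lem:stable}, a strictly balanced $H$ is stable if it is a $4$-connected graph. It is also stable if it is closed, that is, if moving a single edge never turns $H$ into another copy of $H$. Every regular $k$-graph is closed.

Call a copy of $H-e$, for any $e\in H$, a \emph{near-copy}. Let $a\cdot s!$ be the number of near-copies $J$ on the vertex set $[k+s]$ such that $[k]\in\cl J\setminus J$, and set
$$\gamma\,=\,\gamma(H)\,:=\,\bigg(a\cdot\frac{m^m}{(m-1)^{m-1}}\bigg)^{1/s}.$$
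When $H$ is closed we have simply $a=k!\,e(H)/|\Aut(H)|$. Our main result is as follows.

\begin{thm}\label{thm:main}
Let $H$ be a stable, strictly balanced $k$-graph. There exists $c=c(H)>0$ such that, with high probability, $G^k_{n,p}$ percolates if $\gamma np^\lambda\ge1+n^{-c}$, and fails to percolate if $\gamma np^\lambda\le1-n^{-c}$. In particular,
$$p_c(n,H)\,=\,\big(1+O(n^{-c})\big)(\gamma n)^{-1/\lambda}.$$
\end{thm}

To see where $\gamma$ comes from, put $z=np^\lambda$ and pretend that edges end up infected independently, with probability $\varphi p$. Then we should have
\begin{equation}\label{eq:phi}
\varphi\,=\,1+az^s\varphi^m,
\end{equation}
and this equation has a positive root exactly when $\gamma z\le1$. Let $\varphi(z)$ be its least positive root. This does give the size of the closure.

\begin{thm}\label{thm:density}
Let $H$ be as in Theorem~\ref{thm:main}, and let $np^\lambda=z$, where $0<z<1/\gamma$ is fixed. Then $e\big(\cl{G^k_{n,p}}\big)\big/\big(p\binom nk\big)\to\varphi(z)$ in probability.
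\end{thm}

Since $\varphi(z)\le\varphi(1/\gamma)=m/(m-1)$, the process achieves very little right up to the threshold. We single out two cases of Theorem~\ref{thm:main}. The first shows that $K_3$ and $K_4$ are the only exceptional cliques, in any uniformity.

\begin{cor}\label{cor:clique}
Let $r>k\ge2$, with $(k,r)\ne(2,3),(2,4)$, and let $m=\binom rk-1$. Then
$$p_c\big(n,K_r^{(k)}\big)\,\sim\,\bigg(\frac{(r-k)!\,(m-1)^{m-1}}{m^m\,n^{r-k}}\bigg)^{1/(m-1)}.$$
\end{cor}

The second gives an asymptotically exact answer to Problem~6 of~\cite{BBM}, on random $H$, and settles Problem~2 of that paper, on sharpness, for almost all graphs.

\begin{cor}\label{cor:random}
Fix $k\ge2$. With probability tending to $1$ as $r\to\infty$, the random $k$-graph $H=G^k_{r,1/2}$ satisfies the hypotheses of Theorem~\ref{thm:main}, and as $n\to\infty$,
$$p_c(n,H)\,\sim\,\bigg(\frac{(m-1)^{m-1}}{k!\,(m+1)\,m^m\,n^{r-k}}\bigg)^{1/(m-1)}.$$
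\end{cor}

The theorem also covers the strictly balanced complete bipartite graphs and the hypercubes of dimension at least three. As far as we know, even the order of magnitude of $p_c$ was open for $K_5^{(3)}$, for $K_{4,4}$, and for a random graph $H$.

The main difficulty is the lower bound, for which we must count all the ways of infecting an edge without losing even a constant factor per vertex. The plan of comparing them with the tree-like ways, at a price governed by the number of surplus edges, is that of~\cite{LP} and~\cite{BKKP}, where it is carried out by arguments particular to the cliques in question. The obstacle is that a few surplus edges may set off a long cascade of further infections. Our new ingredient avoids following this cascade. We enclose the infected edges in a closed $k$-graph, made of one small clique and some trees of blocks, and we maintain this enclosure during a merging process modelled on the Clique Process of~\cite{BBM}.

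Section~\ref{sec:upper} contains the proof of the upper bound in Theorem~\ref{thm:main}, and Section~\ref{sec:lower} those of the lower bound and of Theorem~\ref{thm:density}. We deduce the two corollaries in Section~\ref{sec:cor}. In Section~\ref{sec:other} we give further examples, show that stability cannot be dropped, and list some open problems.

\section{An upper bound for stable hypergraphs}\label{sec:upper}

In this section and the next, $H$ is a fixed stable, strictly balanced $k$-graph. All constants, including those implicit in $O(\cdot)$, depend only on $H$. Our aim here is the following.

\begin{prop}\label{prop:upper}
If $c>0$ is sufficiently small and $\gamma np^\lambda\ge1+n^{-c}$, then $G^k_{n,p}$ percolates with high probability.
\end{prop}

We shall apply Janson's inequality to the tree-like ways of infecting a given edge. As in~\cite{LP}, we use only trees whose main branches have equal size. The work lies in describing how two such trees can overlap, which is done in Lemmas~\ref{lem:split}--\ref{lem:overlap}. We begin with some basic facts. Define the \emph{excess} of a non-empty $k$-graph $F$ by
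$$x(F)\,:=\,e(F)-1-\lambda\big(v(F)-k\big)\,\in\,\tfrac1s\ZZ.$$

\begin{obs}\label{obs:basic}
$(a)$ Every vertex of $H$ has degree at least $\lambda+1>2$. Hence $V(\cl G)=V(G)$ for every $G$, and every near-copy has $k+s$ vertices and has a block as its closure.

$(b)$ If $F$ is a non-empty proper subgraph of a near-copy, then $x(F)\le0$, with equality only if $F$ is a single edge.
\end{obs}

\begin{proof}
The weak form of~\eqref{eq:bal} also holds when $|U|=k$. So deleting a vertex of $H$ leaves at most $1+\lambda(s-1)=m-\lambda$ edges, which gives $(a)$. Part $(b)$ follows from~\eqref{eq:bal} if $k<v(F)<k+s$, and from $e(F)<m$ if $v(F)=k+s$.
\end{proof}

We say that $G\cup B$ is obtained by \emph{gluing} the block $B$ to $G$ if $V(G)\cap V(B)$ is an edge of both. A \emph{block tree} is a $k$-graph obtained from a single edge by gluing on blocks one after another. Stability is used only through the next lemma.

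\begin{lemma}\label{lem:glue}
Let $G'$ be obtained from a $k$-graph $G$ by gluing on blocks one after another. If $J\subset G'$ is a near-copy, then either $J\subset G$, or $\cl J$ is one of the glued blocks. In particular, block trees are closed.
\end{lemma}

\begin{proof}
By induction we may assume that $G'=G\cup B$. If $V(J)\subset V(G)$ then $J\subset G$. If $V(J)\subset V(B)$ then the block $\cl J$ is contained in $B$, and so equals it. Suppose that neither holds, and let $K$ be the complete $k$-graph on $V(G)$. By stability, $J$ extends to a copy $H'\subset B\cup K$ of $H$. Every edge of $H'$ lies in $U_1=V(J)\cap V(B)$ or in $U_2=V(J)\cap V(K)$. These are proper subsets of $V(J)$, so each contains an edge, and $|U_1|+|U_2|\le 2k+s$. Thus
$$e(H)\,\le\,2+\lambda\big(|U_1|+|U_2|-2k\big)\,\le\,2+\lambda s\,=\,e(H).$$
The first inequality is strict unless $|U_1|=|U_2|=k$, and then the second is strict. This is a contradiction.
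\end{proof}

A \emph{gate} is a pair $(J,g)$, where $J$ is a near-copy and $g\in\cl J\setminus J$. Its \emph{inputs} are the $m$ edges of $J$, its \emph{output} is $g$, its block is $\cl J$, and its \emph{new vertices} are the $s$ vertices of $V(J)\setminus g$. There are $a\cdot s!$ gates with a given output and given new vertices.

A \emph{derivation} with \emph{root} $f$ is either the single \emph{leaf} $f$, or a gate with output $f$ (the \emph{top} gate) together with a derivation rooted at each of its inputs. Clearly the leaves of a derivation infect its root. A \emph{forest} is a finite sequence of derivations. A forest of $q$ derivations with $N$ gates in all has $q+\lambda sN$ leaves, counted with multiplicity.

A derivation is \emph{proper} if the new vertices of its gates are all distinct and lie outside the root. In this case, adding its blocks from the top down builds a block tree. Every edge of a block other than the output contains a new vertex of that gate. Hence the leaves are distinct, and two blocks share an edge only if it is an input of one gate and the output of the other.

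Let $\tau_N=\frac1{(m-1)N+1}\binom{mN}{N}$ be the Fuss--Catalan number, which counts $m$-ary plane trees with $N$ internal nodes. We use the standard facts that
\begin{equation}\label{eq:FC}
\Omega\big(N^{-3/2}\big)\,\gamma^{sN}\,\le\,\tau_Na^N\,\le\,\gamma^{sN}\qquad\text{and}\qquad\sum_{N\ge0}\tau_N(az^s)^N=\varphi(z)
\end{equation}
for $N\ge1$ and $0\le z\le1/\gamma$, respectively.

\begin{lemma}\label{lem:count}
$(a)$ There are $\tau_Na^N(n-k)_{sN}$ proper derivations in $[n]$ with a given root and $N$ gates, where $(\cdot)_j$ denotes the falling factorial.

$(b)$ Let $R\subset[n]$ and $M>|R|+sN$. Consider the forests in $[n]$ that consist of $q$ derivations with roots inside $R$, and have $N$ gates and exactly $sN-i$ vertices outside $R$. There are at most $M^{(k+1)q+2i}\,\gamma^{sN}n^{sN-i}$ of them.
\end{lemma}

\begin{proof}
Ordering the inputs of each gate lexicographically turns a derivation into an $m$-ary plane tree, its \emph{shape}. For $(a)$, choose the shape and then the gates from the top down.

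For $(b)$, there are at most $M^{(k+1)q}$ choices for the roots and the sizes of the derivations, and then at most $(\gamma^s/a)^N$ for their shapes. List the $sN$ new vertices gate by gate. Exactly $i$ terms of the list lie in $R$ or repeat an earlier term, so there are at most $M^{2i}n^{sN-i}$ lists. Given the list, there are at most $(a\cdot s!)^N$ choices for the gates, and each forest arises from $s!^N$ lists.
\end{proof}

Given a set $U$ of vertices, call a gate $(J,g)$ \emph{full} if $V(J)\subset U$, \emph{empty} if $U\cap V(J)\subsetneq g$, and \emph{partial} otherwise. Note that a gate whose output or one of whose inputs lies inside $U$ is not empty. Define the \emph{weight} of the gate to be
$$\lambda\,\big|U\cap(V(J)\setminus g)\big|\,-\,e(J[U])\,+\,\one[g\subset U].$$

\begin{lemma}\label{lem:split}
Full and empty gates have weight zero, and partial gates have weight at least $1/s$. If a proper derivation has root $f$ and leaf set $W$, and $U\subset V(W)$, then the weights of its gates sum to
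\begin{equation}\label{eq:sum}
\lambda|U\setminus f|-e(W[U])+\one[f\subset U].
\end{equation}
Moreover, $e(W[U])<\lambda|U|$ if $U\ne\emptyset$.
\end{lemma}

\begin{proof}
The claim for full and empty gates is immediate. Consider a partial gate with $j$ new vertices in $U$. If $g\subset U$ then $j<s$, and the weight is $1+\lambda j-e(J[U])$. This equals $1$ if $j=0$, and is positive by~\eqref{eq:bal} otherwise. If $g\not\subset U$ then $j\ge1$ and $|U\cap V(J)|\le k+j-1$, so $e(J[U])\le1+\lambda(j-1)<\lambda j$. In each case the weight is a positive multiple of $1/s$.

The sum telescopes to~\eqref{eq:sum}, since each input is either a leaf or the output of the gate below it. So~\eqref{eq:sum} is non-negative, which gives the last claim if $U$ meets $f$. If $U$ misses $f$, then a highest gate with a vertex in $U$ is partial, so~\eqref{eq:sum} is positive.
\end{proof}

The next lemma says that the full gates can be read off from the leaves, given a little extra information.

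\begin{lemma}\label{lem:recon}
Let a proper derivation have root $f$, leaf set $W$ and at least one gate. Let $F\subset W$, and let $\Phi$ be the set of gates that are full for $U=V(F)\cup f$. Let $E$ be the set of inputs of $\Phi$ that are neither in $F$ nor outputs of $\Phi$, and let $E'$ be the set of outputs of $\Phi$ that are not inputs of $\Phi$. Then $(F,E,E')$ determines $\Phi$. In particular, a proper derivation is determined by its root and its leaf set.
\end{lemma}

\begin{proof}
The $k$-graph $\cl{F\cup E}$ lies in the block tree of the derivation, and has all its vertices in $U$. By Lemma~\ref{lem:glue}, the closure of any near-copy in it is the block of a full gate. Conversely, by induction from the bottom up, it contains the inputs of every full gate. So $F\cup E$ determines the blocks of the full gates.

Join two of these blocks if they share an edge. Each component is a tree and contains exactly one edge of $E'$, namely the output of its top gate. This determines the output of every block. The inputs of a block are then its other edges that lie in $F\cup E$ or in another of the blocks. For the last statement take $F=W$, so that $E=\emptyset$ and $E'=\{f\}$.
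\end{proof}

Now fix an edge $f$ and an integer $N\ge2$, and put $N'=mN+1$. Let $\D$ be the set of proper derivations in $[n]$ whose top gate $(J,f)$ is such that $J\cup\{f\}$ is a copy of $H$, and which have exactly $N$ gates below each input of $J$. For a $k$-graph $F$, write
$$u(F)=|V(F)\setminus f|\qquad\text{and}\qquad y(F)=1+\lambda u(F)-e(F).$$

\begin{lemma}\label{lem:overlap}
Let $W$ be the leaf set of a member of $\D$. Then $y(F)\ge0$ for all $F\subset W$, and:
\begin{itemize}
\item[$(a)$] for each $y\ge0$, at most $N^{O(y+1)}$ subgraphs $F\subset W$ have $y(F)=y$;
\item[$(b)$] each $F\subset W$ lies in the leaf sets of at most $N^{O(y(F)+1)}(\gamma n)^{sN'-u(F)}$ members of $\D$;
\item[$(c)$] if $\emptyset\ne F\subset W$ and $y(F)\le1$, then $u(F)\ge sN$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $U=V(F)\cup f$, $u=u(F)$ and $y=y(F)$. In any member of $\D$ whose leaves include $F$, call a leaf \emph{missing} if it lies inside $U$ but is not in $F$. By Lemma~\ref{lem:split}, $y$ equals the total weight plus the number of missing leaves. So $y\ge0$, and there are at most $sy$ partial gates and at most $y$ missing leaves.

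$(a)$ A gate that is not partial is full if its output lies inside $U$, and is empty otherwise. Working from the top down, we can therefore recover $U$ from the partial gates and their intersections with $U$. The missing leaves then determine $F$.

$(b)$ Define $\Phi$, $E$ and $E'$ as in Lemma~\ref{lem:recon}. Each edge of $E$ is a missing leaf or the output of a partial gate, and each edge of $E'$ is $f$ or an input of a partial gate. So $E$ and $E'$ consist of $O(y+1)$ edges inside $U$, and there are $N^{O(y+1)}$ possibilities for $\Phi$. The other $N'-|\Phi|$ gates form a forest whose roots lie inside $U$. Its top gates are partial, so it has at most $sy$ derivations. Exactly $i=u-s|\Phi|$ of its new vertices lie in $U$. These are new vertices of partial gates, so $i\le s^2y$. Since $s(N'-|\Phi|)-i=sN'-u$, the bound follows from Lemma~\ref{lem:count}$(b)$ with $R=U$.

$(c)$ Suppose first that the top gate $(J,f)$ is partial. If it has a new vertex in $U$, then its weight exceeds $1$, by~\eqref{eq:bal} applied to $J\cup\{f\}$. If not, then its weight is $1$; but $U\ne f$, and a highest gate with a new vertex in $U$ is also partial. Either way $y>1$. So the top gate is full. If each of the $m$ branches below it contained a partial gate, then $y\ge m/s>1$. Hence some branch consists of full gates, and $u\ge sN$.
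\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
By monotonicity we may assume that $\theta:=\gamma np^\lambda=1+n^{-c}$. Take $N=\lceil n^{2c}\rceil$. Since $N^2=o(n)$, counting as in Lemma~\ref{lem:count}$(a)$ and using~\eqref{eq:FC} gives $|\D|\ge N^{-2m}(\gamma n)^{sN'}$ for large $n$.

Let $\mu$ be the expected number of members of $\D$ whose leaves all lie in $G^k_{n,p}$. Let $\overline\Delta$ be the expected number of ordered pairs of such members, possibly equal, with a common leaf. By Janson's inequality~\cite[Theorem~2.14]{JLR}, the probability that there is no such member is at most $\exp(-\mu^2/2\overline\Delta)$. We classify the pairs by their set $F$ of common leaves, and note that $(\gamma n)^{-u(F)}p^{-e(F)}=\theta^{-u(F)}p^{y(F)-1}$. By Lemma~\ref{lem:overlap},
$$\frac{\overline\Delta}{\mu^2}\,\le\,N^{O(1)}p^{-1}\theta^{-sN}\,+\sum_{y\in\frac1s\ZZ,\ y>1}N^{O(y+1)}p^{y-1}.$$
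The first term is at most $n^{O(1)}\exp(-n^c/2)$. If $c$ is small, then the sum is at most $N^{O(1)}p^{1/s}=o(n^{-c})$. So $f$ remains uninfected with probability at most $\exp(-n^c)$, and a union bound over $f$ completes the proof.
\end{proof}

\section{Lower bound for $H$-percolation}\label{sec:lower}

In this section we prove the following proposition. Since $\varphi\le m/(m-1)$, it implies the lower bound in Theorem~\ref{thm:main}, by Markov's inequality.

\begin{prop}\label{prop:lower}
Let $c>0$ be sufficiently small, and let $\gamma np^\lambda\le1-n^{-c}$. There is a random variable $X\ge0$ such that $e\big(\cl{G^k_{n,p}}\big)=X$ with high probability, and
$$\Ex(X)\,\le\,\big(\varphi(np^\lambda)+o(1)\big)\,p\binom nk.$$
\end{prop}

A \emph{witness} for an edge $f$ is an inclusion-minimal $k$-graph $W$ with $f\in\cl W$. The key step is to show that each unit of excess multiplies the number of witnesses by only a power of their size.

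\begin{lemma}\label{lem:witness}
Every witness has non-negative excess, and every witness for $f$ of excess zero is the leaf set of a proper derivation with root $f$. There is a constant $C$ such that the number of witnesses for $f$ in $[n]$ with $k+u$ vertices and $\ell=1+\lambda u+x$ edges is at most
$$(2\ell)^{C(x+1)}(\gamma n)^u.$$
\end{lemma}

For graphs, the non-negativity of the excess is due to~\cite{BBM} for cliques and to~\cite{BK} for balanced graphs. To prove the lemma, we first enclose a witness of excess $x$ in a closed structure of complexity $O(x)$ (Lemma~\ref{lem:frame}). We then use this structure to write the witness as a forest with $O(x+1)$ defects (Lemma~\ref{lem:forest}).

\subsection{Structural results}

The \emph{skeleton} of a block tree is the bipartite graph whose \emph{nodes} are its edges and its blocks, with a \emph{link} from each block to each of its edges. By induction on the number of blocks, the skeleton is a tree, and
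\begin{equation}\label{eq:subtree}
\text{the nodes containing any given vertex form a subtree.}
\end{equation}
It follows that a subtree of the skeleton which contains all the edges of each of its blocks is itself the skeleton of a block tree, and that a block tree can be built by gluing starting from any one of its edges.

Two vertices of a $k$-graph are \emph{adjacent} if some edge contains both. Paths, components and neighbours in a $k$-graph refer to this relation.

\begin{defn}
A \emph{frame} consists of a vertex set $S$, the \emph{core}, and a collection of block trees, the \emph{pieces}, which are pairwise vertex-disjoint outside $S$. Each piece $T$ has at most two distinguished edges, its \emph{ends}, and their union is $V(T)\cap S$.

A piece with two distinct ends $g,g'$ is a \emph{bridge}. It is \emph{short} if it contains a path on at most $k+s$ vertices from $g\setminus g'$ to $g'\setminus g$ that avoids $g\cap g'$. The frame is \emph{good} if it has no short bridge. Its \emph{size} is $|S|$ plus the number of bridges. Its \emph{hull} is the union of the pieces and the complete $k$-graph on $S$.
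\end{defn}

The infection cannot escape from the hull of a good frame.

\begin{lemma}\label{lem:hull}
In a good frame, the only edges of a piece that lie inside the core $S$ are its ends. If $J$ is a near-copy in the hull, then either $V(J)\subset S$ or $\cl J$ is a block of a piece. In particular, the hull is closed.
\end{lemma}

\begin{proof}
An edge inside $g\cup g'$, other than $g$ and $g'$, meets both $g\setminus g'$ and $g'\setminus g$, and so would make a bridge with these ends short. This proves the first claim.

Now suppose that $V(J)\not\subset S$. Let $Q$ be a maximal subset of $V(J)\setminus S$ that is connected under adjacency in $J$, and let $Q'\subset S$ be the set of its other neighbours in $J$. All the edges of $J$ that meet $Q$ belong to one piece $T$, so $Q'$ lies in the union of the ends of $T$. If $T$ has two ends $g,g'$, then $Q'$ cannot meet both $g\setminus g'$ and $g'\setminus g$, since a path through $Q$ would make $T$ short. So in every case $Q'$ lies inside a single edge $h$ of $T$.

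Replace the vertices of $J$ outside $Q\cup Q'$ by fresh vertices, and let $K$ be the complete $k$-graph on these and the vertices of $h$. We obtain a near-copy $J'\subset K\cup T$. A vertex of $Q$ lies in at least two edges of $J'$, and these are edges of $T$, so $J'\not\subset K$. Since $K\cup T$ is obtained from $K$ by gluing on blocks, Lemma~\ref{lem:glue} shows that $\cl{J'}$ is a block of $T$. Hence no vertex was replaced, and $J=J'$.
\end{proof}

Next we show that a vertex can be moved into the core at bounded cost. We use the following operation.

\begin{splitting}
Let $T$ be a piece of a frame, and let $\A$ be a non-empty set of nodes of its skeleton.
\begin{enumerate}
\item[1.] Mark the nodes of $\A$ and the ends of $T$. Then mark the nodes of degree at least three in the smallest subtree that contains them. Finally, mark all the edges of each marked block.
\item[2.] Add the vertices of all marked nodes to the core.
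\item[3.] Replace $T$ by one piece for each component of the unmarked part of the skeleton. This piece consists of the component and its marked neighbours, which become its ends.
\end{enumerate}
\end{splitting}

The result is a frame. Indeed, a marked neighbour of an unmarked node must be an edge. A component has at most two marked neighbours, since every branch point of the subtree spanned by the marked nodes is marked. The conditions on vertex sets follow from~\eqref{eq:subtree}. The new hull contains the old one and has the same vertices, and the other pieces are unaffected. Only $O(|\A|)$ nodes are marked, and there are fewer new bridges than marked nodes, so the size grows by $O(|\A|)$.

\begin{lemma}\label{lem:add}
There is a constant $A_0$ with the following property. Given a good frame and a vertex $w$ of its hull, there is a good frame whose core contains $w$ and the old core, whose hull contains the old hull and has the same vertices, and whose size is larger by at most $A_0$.
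\end{lemma}

\begin{proof}
If $w$ is not in the core, split its piece, taking $\A$ to be a single edge containing $w$. This creates $O(1)$ bridges, which may be short. We claim that a short bridge with ends $g,g'$ can be split, with $|\A|\le2(k+s)$, in such a way that the two ends of each new bridge have more than $|g\cap g'|$ common vertices. Distinct edges have at most $k-1$ common vertices. So after $k$ rounds, in each of which we split every short bridge in this way, the frame is good, and we have made $O(1)$ splits in all.

To prove the claim, let $P$ be a path showing that the bridge is short, and call the path from $g$ to $g'$ in the skeleton the \emph{spine}. By~\eqref{eq:subtree}, every node of the spine contains $g\cap g'$. The nodes that meet $P$ form a subtree containing $g$ and $g'$, so every node of the spine also contains a vertex of $P$. For each vertex of $P$, the nodes of the spine that contain it form an interval, possibly empty. Let $\A$ be the set of endpoints of these intervals.

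Every marked node is on the spine or is an edge of a marked block of the spine. Hence the ends $h,h'$ of a new bridge are on the spine, and the nodes strictly between them are unmarked. There is at least one such node, and it contains a vertex $w'$ of $P$. The interval of $w'$ has marked endpoints, so it includes $h$ and $h'$. Thus $h\cap h'$ contains both $g\cap g'$ and $w'\notin g\cap g'$, as claimed.
\end{proof}

Say that a good frame \emph{encloses} a $k$-graph $F$ if its hull contains $F$ and has the same vertices as $F$. Set $A=A_0m(k+s+1)$.

\begin{lemma}\label{lem:frame}
Every witness $W$ has $x(W)\ge0$, and is enclosed by a good frame with the following properties. If $x(W)=0$, then the core is empty and there is one piece. If $x(W)>0$, then the size is at most $A\big(2s\,x(W)-1\big)$.
\end{lemma}

We construct the frame by the following process.

\begin{frameproc}
Maintain a partition of the edges of $W$ into \emph{clusters}, each with a good frame enclosing it. At the start each edge is a cluster, and is the only piece of its frame. Repeat the following for as long as possible.
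\begin{enumerate}
\item[1.] If the hulls of two clusters share an edge, then merge these clusters.
\item[2.] Otherwise, if some near-copy $J$ lies in the union of the hulls but not in a single hull, then merge all the clusters whose hulls contain an edge of $J$.
\end{enumerate}
The frame of the merged cluster is specified in the proof below.
\end{frameproc}

\begin{proof}[Proof of Lemma~\ref{lem:frame}]
We show by induction that every cluster satisfies the conclusion of the lemma. This is clear at the start. Suppose that $W_1,\dots,W_j$, where $2\le j\le m$, merge to form $W^*$. Let $Z$ be the set of vertices that lie in at least two of them, and let $\delta=x(W^*)-\sum_ix(W_i)$. We claim that
\begin{equation}\label{eq:gain}
\delta\ge0\qquad\text{and}\qquad|Z|\le k+s+\delta.
\end{equation}
In Step~1 this holds because $|Z|\ge k$ and $\delta=1+\lambda(|Z|-k)$. In Step~2, let $F_i$ be the part of $J$ in the hull of $W_i$. The $F_i$ partition the $m=1+\lambda s$ edges of $J$, and so
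\begin{equation}\label{eq:delta}
\delta\,=\,\lambda\omega-\sum_ix(F_i),\qquad\text{where}\quad\omega\,=\,\sum_i\big|V(W_i)\setminus V(F_i)\big|-\big|V(W^*)\setminus V(J)\big|.
\end{equation}
Now $\omega\ge|Z\setminus V(J)|$, and $x(F_i)\le0$ by Observation~\ref{obs:basic}. This proves~\eqref{eq:gain}, and hence $x(W^*)\ge0$. To construct the frame, we distinguish two cases.

\medskip
\noindent\textbf{Case 1}: $\delta=0$, and at most one $W_i$ has positive excess.
\medskip

We are in Step~2, and we may assume that $x(W_i)=0$ for $i\ge2$. By~\eqref{eq:delta} and Observation~\ref{obs:basic}, each $F_i$ is a single edge $g_i$, and $\omega=0$. The latter means that $V(W_i)\cap V(J)=g_i$ for each $i$, and that the $W_i$ are vertex-disjoint outside $V(J)$. So $\cl J$ and the hulls of $W_2,\dots,W_j$ together form a block tree $T'$, which meets $V(W_1)$ exactly in $g_1$.

If $g_1$ lies inside the core of $W_1$, add $T'$ to the frame of $W_1$ as a piece with the single end $g_1$. Otherwise $g_1$ belongs to a piece $T$, which we replace by $T\cup T'$. This creates no short bridge, since an excursion of a path into $T'$ can be replaced by one step inside $g_1$. The core, the size and the excess are the same as those of $W_1$, as required.

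\medskip
\noindent\textbf{Case 2}: $\delta>0$, or at least two of the $W_i$ have positive excess.
\medskip

For each $i$, use Lemma~\ref{lem:add} to move the vertices of $Z\cap V(W_i)$ into the core of $W_i$. Then take the union of the cores, and keep all the pieces. This is a good frame enclosing $W^*$. By~\eqref{eq:gain}, its size is at most
$$\sum_{i\,:\,x(W_i)>0}A\big(2s\,x(W_i)-1\big)\,+\,A\max\{1,s\delta\}.$$
If $\delta>0$, then $1\le s\delta\le2s\delta-1$. If $\delta=0$, then the sum has at least two terms. In both cases the size is at most $A(2s\,x(W^*)-1)$, which completes the induction.

\medskip
When the process stops, the hulls are edge-disjoint, and every near-copy in their union lies in one of them. By Lemma~\ref{lem:hull}, each hull contains the closure of its cluster. So the union of the closures of the clusters is closed, and equals $\cl W$. Since $W$ is a witness, minimality implies that there is only one cluster.
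\end{proof}

We now use the frame to extract a forest.

\begin{lemma}\label{lem:forest}
Let $W$ be a witness for $f$, enclosed by a good frame with core $S\supset f$. There is a forest on the vertices of $W$, with all roots inside $S$, whose leaves are the edges of $W$, once each, together with some \emph{spare} leaves. The number of spare leaves is at most the number of bridges.
\end{lemma}

\begin{proof}
Starting from $W$, repeatedly choose an infected near-copy $J$ whose closure is not yet fully infected, and infect all of $\cl J$. By Lemma~\ref{lem:hull}, either $V(J)\subset S$, or $\cl J$ is a block $B$ of a piece. In the latter case write $J_B=J$, and call $B$ the \emph{source} of the edges newly infected at this step. Each block is used at most once.

The roots of the forest are the edges inside $S$ that belong to $W$ or have a source. We treat them in turn by the following recursive procedure.

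\begin{searchalg}
On reaching an edge $h$, apply the first rule that fits.
\begin{enumerate}
\item[1.] If $h$ is reached as an input, and either lies inside $S$ or has been reached before, make it a spare leaf.
\item[2.] If $h\in W$, make it a leaf.
\item[3.] Otherwise $h$ has a source $B$. If $B$ has been visited before, make $h$ a spare leaf. If not, visit $B$, attach the gate $(J_B,h)$, and go on to each of its inputs.
\end{enumerate}
\end{searchalg}

The leaves made by Rule~2 are distinct, and form a set $W'\subset W$. We claim that $\cl{W'}$ contains every edge $h$ that is reached by the search or is an edge of $\cl W$ inside $S$. We use induction on the time at which $h$ was infected. If $h\in W$, then $h\in W'$. If $h$ has a source $B$, then $B$ was visited, so the edges of $J_B$ were reached, and they were infected before $h$. Otherwise $h$ was infected from earlier edges inside $S$. This proves the claim. In particular $f\in\cl{W'}$, and so $W'=W$.

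To count the spare leaves, take the skeletons of all the pieces and identify all their ends to a single node. The cycle rank of the resulting multigraph is the number of bridges. By the first part of Lemma~\ref{lem:hull}, our algorithm is a search of this multigraph from that node. It traverses each link at most once, because an edge with source $B$ does not belong to $J_B$. Each spare leaf comes from a different traversal that arrives at a node already visited, and the number of such traversals is at most the cycle rank.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:witness}]
Let $W$ be a witness for $f$ with $k+u$ vertices, $\ell$ edges and excess $x$. By Lemmas~\ref{lem:frame} and~\ref{lem:add}, we have $x\ge0$, and $W$ is enclosed by a good frame of size $O(x+1)$ whose core $S$ contains $f$. Suppose that the forest given by Lemma~\ref{lem:forest} has $q$ derivations, $N$ gates and $b$ spare leaves, so $b=O(x+1)$. Each vertex of $V(W)\setminus S$ is a new vertex of some gate, so $k+u-|S|=sN-i$ for some $i\ge0$. Counting leaves gives $\ell+b=q+\lambda sN$, which rearranges to
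\begin{equation}\label{eq:qi}
q+\lambda i\,=\,1+x+b+\lambda\big(|S|-k\big).
\end{equation}
Hence $q$ and $i$ are also $O(x+1)$, and $sN=u+O(x+1)$.

To specify $W$, we first choose the numbers $|S|$, $q$, $i$ and $b$, which determine $N$. We then choose $S$, in at most $n^{|S|-k}$ ways. By Lemma~\ref{lem:count}$(b)$, with $M=O(\ell)$, there are at most $(2\ell)^{O(x+1)}\gamma^un^{k+u-|S|}$ choices for the forest. Finally, there are $(2\ell)^{O(x+1)}$ choices for its spare leaves. Multiplying these gives the stated bound.

If $x=0$, then by Lemma~\ref{lem:frame} $W$ is enclosed by a single block tree, which is closed and so contains $f$. We may take $S=f$, and this tree as the only piece, with end $f$. Then $b=0$, and~\eqref{eq:qi} forces $q=1$ and $i=0$. So $W$ is the leaf set of a proper derivation.
\end{proof}

\subsection{The bootstrap argument}

It remains to exclude large witnesses. As in~\cite{BBM}, we do so by finding a witness of intermediate size, an idea due to Aizenman and Lebowitz~\cite{AL}.

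\begin{lemma}\label{lem:AL}
Let $L\ge1$. If some edge of $\cl G$ has no witness in $G$ with at most $L$ edges, then $G$ contains a witness $W$, for some edge, with $L<e(W)\le mL$.
\end{lemma}

\begin{proof}
Infect the edges one at a time, and let $f$ be the first with no witness of at most $L$ edges. It is infected by $m$ earlier edges, so its smallest witness has at most $mL$ edges.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Put $\theta=\gamma np^\lambda$, $L=n^{2c}$ and $\Lambda=(2mL)^C$. We take $c$ so small that $L\Lambda(\Lambda p)^{1/s}=o(1)$. By Lemma~\ref{lem:witness}, the expected number of witnesses in $G^k_{n,p}$ for a given edge, with $k+u$ vertices and $\ell=1+\lambda u+x\le mL$ edges, is at most
\begin{equation}\label{eq:first}
\Lambda^{x+1}(\gamma n)^up^{1+\lambda u+x}\,=\,p\,\Lambda\,\theta^u(\Lambda p)^x.
\end{equation}
If $\ell>L$ then $u+x\ge(L-1)/\lambda$. Since $\theta$ and $\Lambda p$ are both at most $1-n^{-c}$, the bound~\eqref{eq:first} is then $\exp(-\Omega(n^c))$. There are only $n^{O(1)}$ choices for the edge, $u$ and $x$. So by Lemma~\ref{lem:AL}, with high probability every edge of $\cl{G^k_{n,p}}$ has a witness with at most $L$ edges.

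Let $X$ be the number of edges with such a witness. For a given edge, the expected number of witnesses of excess zero is at most
$$\sum_{N\ge0}\tau_Na^Nn^{sN}p^{1+\lambda sN}\,=\,p\,\varphi(np^\lambda),$$
by Lemmas~\ref{lem:witness} and~\ref{lem:count}$(a)$. By~\eqref{eq:first}, those with positive excess and at most $L$ edges contribute $O\big(pL\Lambda(\Lambda p)^{1/s}\big)=o(p)$. The bound on $\Ex(X)$ follows.
\end{proof}

Theorem~\ref{thm:main} follows from Propositions~\ref{prop:upper} and~\ref{prop:lower}. We can also now find the size of the closure.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
In view of the bound on $\Ex(X)$ in Proposition~\ref{prop:lower}, it is enough to show that the closure has at least $(\varphi(z)-o(1))p\binom nk$ edges with high probability. Fix $N_0$. Let $Y$ count the proper derivations with at most $N_0$ gates whose leaves lie in $G^k_{n,p}$, and let $Y'$ count the pairs of distinct such derivations with the same root. The closure has at least $Y-Y'$ edges.

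By the last part of Lemma~\ref{lem:split}, every non-empty subgraph $F$ of one of the leaf sets satisfies $n^{v(F)}p^{e(F)}\to\infty$. So by Chebyshev's inequality, with high probability
$$Y\,=\,\big(1+o(1)\big)\,p\binom nk\sum_{N\le N_0}\tau_N(az^s)^N.$$
Next, let $W$ and $W'$ be the leaf sets of two proper derivations with the same root, and put $U=V(W)\cap V(W')$. Then
$$x(W\cup W')\,=\,1+\lambda\big(|U|-k\big)-e(W\cap W').$$
By Lemma~\ref{lem:split}, applied to each derivation, this is at least $1/s$ unless $W=W\cap W'=W'$. In that case the derivations coincide, by Lemma~\ref{lem:recon}. Hence $\Ex(Y')=o(pn^k)$. Letting $N_0\to\infty$ and using~\eqref{eq:FC} completes the proof.
\end{proof}

\section{The thresholds for cliques and random hypergraphs}\label{sec:cor}

To apply Theorem~\ref{thm:main} we need a convenient test for stability.

\begin{lemma}\label{lem:stable}
Let $H$ be strictly balanced. If $H$ is a $4$-connected graph, then it is stable. If $H$ is a closed $k$-graph, then it is stable and $a=k!\,e(H)/|\Aut(H)|$.
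\end{lemma}

\begin{proof}
Let a block $B$ and a complete $k$-graph $K$ meet in an edge $g$. Both are closed, so it suffices to show that every near-copy $J\subset B\cup K$ has all its vertices in $B$ or all in $K$. This is clear if $H$ is a $4$-connected graph, since $J$ is then $3$-connected.

Suppose that $H$ is closed, so that $B$ is a copy of $H$, and that $J$ is a counterexample. Let $Q=V(J)\setminus V(K)$, so $1\le|Q|\le s$. The edges of $J$ that meet $Q$ belong to $B[Q\cup g]\setminus\{g\}$. If $|Q|<s$, then by~\eqref{eq:bal} there are fewer than $\lambda|Q|$ of these, and $J$ has fewer than $1+\lambda(s-|Q|)$ other edges. If $|Q|=s$, then $J$ omits a vertex of $g$, so it has at most $m-\lambda$ edges in $B$, and it has at most one in $K$. Either way $e(J)<m$, a contradiction.

Finally, when $H$ is closed, the map $J\mapsto J\cup\{[k]\}$ is a bijection from the near-copies counted by $a\cdot s!$ to the copies of $H$ on $[k+s]$ that contain the edge $[k]$. There are $e(H)\,k!\,s!/|\Aut(H)|$ of these.
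\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clique}]
The clique $K_r^{(k)}$ is closed, and $k!\binom rk/r!=1/(r-k)!$. So we need only check that it is strictly balanced. We have
$$\lambda s\,=\,\binom rk-2\,=\,\sum_{j=k}^{r-1}\binom j{k-1}-1\,\ge\,ks-1\,>\,s.$$
The function $\psi(j)=\binom jk-1-\lambda(j-k)$ is convex for $j\ge k$, with $\psi(k)=0$ and $\psi(r)=1$. It therefore suffices to show, when $s\ge2$, that $\psi(r-1)=1+\lambda-\binom{r-1}{k-1}$ is negative. This is equivalent to
$$\sum_{j=k}^{r-2}\bigg(\binom{r-1}{k-1}-\binom j{k-1}\bigg)\,>\,s-1.$$
The sum has $s-1$ terms, each at least $1$. The first is at least $2$, because $(k,r)\ne(2,4)$.
\end{proof}

For graphs, the strict balance of a random $H$ goes back to~\cite{BKK}. We include a short proof for all $k$.

\begin{proof}[Proof of Corollary~\ref{cor:random}]
All asymptotics here are as $r\to\infty$. By Chernoff's inequality, with high probability $\lambda\sim r^{k-1}/(2\,k!)$, every degree of $H$ is $(k+o(1))\lambda$, and every set of $j$ vertices spans $\frac12\binom jk+o(r^k)$ edges. Fix a small $\eta>0$, and let $|U|=j$, where $k<j<r$. If $j\le\eta r$, then
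$$e(H[U])-1\,\le\,\binom jk-1\,\le\,(j-k)(\eta r)^{k-1}\,<\,\lambda(j-k).$$
If $\eta r<j\le(1-\eta)r$, then $e(H[U])\le(1-\eta+o(1))\lambda j<\lambda(j-k)$. If $i=r-j<\eta r$, then the vertices outside $U$ meet at least $i\big((k+o(1))\lambda-\eta r^{k-1}\big)>1+\lambda i$ edges, which is equivalent to~\eqref{eq:bal}. So $H$ is strictly balanced.

A permutation $\pi$ of $[r]$ that moves $t\ge2$ vertices moves at least $\frac tk\binom{r-2}{k-1}$ of the $k$-sets. Hence there are $\Omega(tr^{k-1})$ disjoint pairs $(g,\pi(g))$ of distinct $k$-sets. Each pair independently has $g\in H$ and $\pi(g)\notin H$ with probability $1/4$. So $|\pi(H)\setminus H|\le1$ with probability $\exp(-\Omega(tr^{k-1}))$. There are at most $r^t$ such permutations, so with high probability $|\pi(H)\setminus H|\ge2$ for every $\pi$ other than the identity. Then $H$ is closed and has no non-trivial automorphism. By Lemma~\ref{lem:stable}, Theorem~\ref{thm:main} applies with $a=k!\,(m+1)$.
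\end{proof}

\section{Further examples, and open problems}\label{sec:other}

We record two more families of graphs covered by Theorem~\ref{thm:main}. The first gives a sharp answer to Problem~5 of~\cite{BBM} in the strictly balanced range.

\begin{prop}
Theorems~\ref{thm:main} and~\ref{thm:density} apply, with $a=2e(H)/|\Aut(H)|$, to
\begin{itemize}
\item[$(a)$] the complete bipartite graph $K_{r,t}$, whenever $3\le r\le t<(r-2)^2+r$;
\item[$(b)$] every $d$-regular graph, with $d\ge3$ and at least five vertices, in which each cut with at least two vertices on both sides has at least $2d-2$ edges.
\end{itemize}
\end{prop}

\begin{proof}
Moving an edge creates a triangle in $(a)$ and destroys regularity in $(b)$, so these graphs are closed. Clearly $\lambda>1$, and it remains to check~\eqref{eq:bal}.

In $(a)$, the upper bound on $t$ says that $\lambda<r-1$. The function $ij-1-\lambda(i+j-2)$ is affine in each variable. It vanishes at $(1,1)$, and is negative at the other corners of the rectangles $[1,r]\times[1,t-1]$ and $[1,r-1]\times[1,t]$. So it is negative on both rectangles except at $(1,1)$, as required.

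In $(b)$ we have $\lambda=d/2+(d-2)/s$ and $s\ge3$. We must show that any $i$ vertices, where $1\le i<s$, meet more than $1+\lambda i$ edges. They meet $d$ edges if $i=1$, and at least $di/2+d-1$ otherwise, which suffices.
\end{proof}

Part $(b)$ includes the hypercubes of dimension at least three, by the edge-isoperimetric inequality. Our last example shows that strict balance alone does not even determine the order of $p_c$. Let $H_0$ consist of two disjoint triangles, one edge between them, and two further non-adjacent vertices joined to all six vertices of the triangles.

\begin{prop}\label{prop:unstable}
The graph $H_0$ is strictly balanced, but $p_c(n,H_0)=o(n^{-1/\lambda})$.
\end{prop}

\begin{proof}
There are $8$ vertices and $19$ edges, so $\lambda=17/6$. Since $H_0$ has minimum degree $4$ and no $K_5$, sets of $3,4,5,6,7$ vertices span at most $3,6,9,12,15$ edges, respectively. This gives~\eqref{eq:bal}. Directly from the definition of $H_0$, we have $\cl{H_0}=K_8$, and two cliques of order at least five that meet in an edge span a clique. Moreover, a clique of order at least seven absorbs any vertex with three neighbours in it.

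Let $np^\lambda=z$, where $z>0$ is an arbitrary constant; implicit constants may now depend on $z$. We may assume that $G^2_{n,p}$ contains independent random graphs $\Gamma_1,\Gamma_2,\ldots$, where $\Gamma_j$ has density $2^{-j}p$. Let $t_1$ be a large constant, and let $t_{j+1}=\lceil t_j^{3/2}\rceil$. Lemma~\ref{lem:split} did not use stability, so by its last part the leaf set of any fixed proper derivation has a copy in $\Gamma_1$ with high probability. Such a leaf set spans a clique, so $\cl{\Gamma_1}$ contains a clique of order $t_1$.

Suppose that $\cl{\Gamma_1\cup\dots\cup\Gamma_j}$ contains a clique $K$ of order $t=t_j\le n^{2/5}$, and note that $j=O(\log\log n)$. An \emph{extension} is obtained from a copy of $H_0$ that meets $K$ in exactly two vertices, adjacent in that copy, by deleting the edge between them and one other edge. The clique absorbs every extension in $\Gamma_{j+1}$, and their expected number is $\mu=\Omega(2^{-17j}t^2)$. If $t_1$ is large, then $\mu\ge4t_{j+1}$.

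Suppose that two distinct extensions share $q\ge1$ vertices outside $K$. By~\eqref{eq:bal}, they share at most $\lambda q-1/6$, $1+\lambda(q-1)$ or $\lambda(q-1)$ edges, according as they share two, one or no vertices of $K$. So the expected number of such pairs in $\Gamma_{j+1}$ is
$$O\Big(t^2p^{1/6}+\frac{t^3}{np}+\frac{t^4}n\Big)\,\le\,n^{-\Omega(1)}\mu.$$
All other pairs of distinct extensions are edge-disjoint. By Chebyshev's and Markov's inequalities, with probability $1-O(1/\mu)-n^{-\Omega(1)}$ there are at least $\mu/4\ge t_{j+1}$ extensions that are disjoint outside $K$.

Thus, if $t_1$ is large, then with probability at least $2/3$ we reach a clique of order greater than $n^{2/5}$. Since $2/5>1/\lambda$, with high probability every other vertex has three neighbours in this clique in the next graph $\Gamma_j$. So $p_c(n,H_0)\le(z/n)^{1/\lambda}$ for all large $n$.
\end{proof}

The graph $H_0$ percolates, as $K_4$ does, through the growth of a single clique. Theorem~\ref{thm:main} says nothing about such graphs, nor about those that are balanced only in the sense that equality is allowed in~\eqref{eq:bal}.

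\begin{prob}
Determine $p_c(n,H)$ asymptotically for every balanced $k$-graph $H$. Is it always of order $n^{-1/\lambda}(\log n)^{-\beta}$ for some constant $\beta=\beta(H)$?
\end{prob}

Theorems~\ref{thm:main} and~\ref{thm:density} suggest that, for stable $H$, the whole transition is caused by a single edge. Lubetzky and Peled~\cite{LP} asked the following question for $K_{k+1}^{(k)}$, and it is now natural in general.

\begin{prob}
Let $H$ be stable and strictly balanced, and add the edges of $K_n^{(k)}$ one at a time in a random order. Is it true that, with high probability, the closure has only $O(n^{k-1/\lambda})$ edges one step before percolation occurs?
\end{prob}

\begin{thebibliography}{99}

\bibitem{AL} M.~Aizenman and J.L.~Lebowitz, Metastability effects in bootstrap percolation, \emph{J. Phys. A} \textbf{21} (1988), 3801--3813.

\bibitem{AK} O.~Angel and B.~Kolesnik, Sharp thresholds for contagious sets in random graphs, \emph{Ann. Appl. Probab.} \textbf{28} (2018).

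\bibitem{BBM} J.~Balogh, B.~Bollob\'as and R.~Morris, Graph bootstrap percolation, \emph{Random Structures Algorithms} \textbf{41} (2012), 413--440.

\bibitem{BK} Z.~Bartha and B.~Kolesnik, Weakly saturated random graphs, \emph{Random Structures Algorithms} \textbf{65} (2024).

\bibitem{BKK} Z.~Bartha, B.~Kolesnik and G.~Kronenberg, $H$-percolation with a random $H$, \emph{Electron. Commun. Probab.} \textbf{29} (2024).

\bibitem{BKKP} Z.~Bartha, B.~Kolesnik, G.~Kronenberg and Y.~Peled, Sharp Fuss--Catalan thresholds in graph bootstrap percolation, arXiv:2510.26724.

\bibitem{BC} E.~Bayraktar and S.~Chakraborty, $K_{r,s}$ graph bootstrap percolation, arXiv:1904.12764.

\bibitem{Bol} B.~Bollob\'as, Weakly $k$-saturated graphs, in \emph{Beitr\"age zur Graphentheorie (Kolloquium, Manebach, 1967)}, Teubner, Leipzig, 1968, 25--31.

\bibitem{CLR} J.~Chalupa, P.L.~Leath and G.R.~Reich, Bootstrap percolation on a Bethe lattice, \emph{J. Phys. C} \textbf{12} (1979), L31--L35.

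\bibitem{JLR} S.~Janson, T.~{\L}uczak and A.~Ruci\'nski, \emph{Random Graphs}, Wiley, New York, 2000.

\bibitem{Kol} B.~Kolesnik, The sharp $K_4$-percolation threshold on the Erd\H{o}s--R\'enyi random graph, \emph{Electron. J. Probab.} \textbf{27} (2022).

\bibitem{KMN} B.~Kolesnik, T.~Makai, R.~Nenadov, X.~P\'erez-Gim\'enez, P.~Pra{\l}at and M.~Zhukovskii, The critical activation density in graph bootstrap percolation, arXiv:2605.15066.

\bibitem{LP} E.~Lubetzky and Y.~Peled, The threshold for stacked triangulations, \emph{Int. Math. Res. Not.} (2023); arXiv:2112.12780.

\end{thebibliography}

\end{document}
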